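# The bounded classes in the cohomology of mapping class groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a real cohomology class of the mapping class group $\Gamma_{g,n}$ is bounded if and only if it extends to the Deligne–Mumford compactification. In fact bounded cohomology surjects onto $H^*(\overline{\mathcal M}_{g,n})$. We also determine the bounded classes of every finite-index subgroup.

## 1. Introduction

Let $\Gamma_{g,n}$ be the pure mapping class group of a surface of genus $g$ with $n$ punctures, where $2g-2+n>0$, and put $\Gamma_g=\Gamma_{g,0}$. Coefficients are real unless stated otherwise, so $H^*(\Gamma_{g,n})=H^*(\mathcal M_{g,n})$. A class is *bounded* if it lies in the image of the comparison map $H^*_b\to H^*$.

**Previous results.** Morita [Mo] proved that the vertical Euler class and the odd Miller–Morita–Mumford (MMM) classes are bounded. He conjectured the same for the even MMM classes, and indeed for all of $H^*(\Gamma_g)$ ([Mo, p. 255]; see [Ha, §1]). Bowden [Bw] proved the weaker statement that all MMM classes are hyperbolic. The strongest result I know of is in Hamenstädt's preprint [Ha, Theorem 2]: all MMM classes are bounded. She asks there whether the bounded classes of $\Gamma_g$ are exactly the tautological ones.

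**New results.** We determine all bounded classes.

**Theorem A.** *The comparison map factors as*
$$H^*_b(\Gamma_{g,n})\xrightarrow{\ \bar c\ }H^*(\overline{\mathcal M}_{g,n})\xrightarrow{\ \mathrm{restriction}\ }H^*(\mathcal M_{g,n}),$$
*and $\bar c$ is surjective. Hence a class is bounded if and only if it extends to $\overline{\mathcal M}_{g,n}$.*

By Deligne [De], the bounded classes of degree $k$ are therefore exactly the lowest-weight subspace $W_kH^k(\mathcal M_{g,n})$.

**Corollary B.**

1. *All MMM classes are bounded.*
2. *For $g=12$ and all $g\ge16$, the group $\Gamma_g$ has bounded rational classes that are not tautological. So Hamenstädt's question has a negative answer.*
3. *For every $g\ge3$, the group $\Gamma_g$ has unbounded classes. So Morita's wider conjecture is false.*
4. *A class in $H_*(\Gamma_{g,n})$ has zero $\ell^1$-seminorm if and only if its image in $H_*(\overline{\mathcal M}_{g,n})$ vanishes.*

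*Proof.* Algebraic classes extend to the compactification, which gives (1). Non-tautological algebraic cohomology classes on $\mathcal M_g$ exist for $g=12$ [vZ] and $g\ge16$ [A+], which gives (2). Some $H^k(\mathcal M_g)$ has a weight greater than $k$: see [CGP] for $g=3,5$ and $g\ge7$, [To] for $g=4$, and [PW, Prop. 2.4] for $g=6$. This gives (3). Part (4) is Hahn–Banach duality. ∎

The proof does not use [Bw] or [Ha]. The factorisation, which suffices for (3), is the easy half of Theorem A. The main work is surjectivity.

Now let $\Gamma\le\mathrm{Mod}(S)$ have finite index, and let $\overline{\mathcal T}(S)$ be augmented Teichmüller space. A multicurve, possibly empty, with complementary components $Y_1,\dots,Y_r$ gives a map
$$\prod_i\overline{\mathcal T}(Y_i)/\Gamma_i\longrightarrow\overline{\mathcal T}(S)/\Gamma$$
for all sufficiently small finite-index subgroups $\Gamma_i\le \mathrm{Mod}(Y_i)$. Let $\mathcal I_\Gamma\subset H_*(\overline{\mathcal T}(S)/\Gamma)$ be spanned, over all multicurves, by the images of the products $z_1\times\dots\times z_r$ in which some $z_i$ has degree one. By transfer, this is independent of the $\Gamma_i$.

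**Theorem C.** *The comparison map of $\Gamma$ factors through a map $\bar c:H^*_b(\Gamma)\to H^*(\overline{\mathcal T}(S)/\Gamma)$ whose image is the annihilator of $\mathcal I_\Gamma$.*

**Method.** We compute both sides of $\bar c$ with cochains on pants decompositions (§2). We show that a cocycle of degree at least two that is bounded on reducible tuples can be made bounded everywhere (§§3–5). This follows the outline of Mineyev's argument for hyperbolic groups [Mi], and is analogous to the extension of quasi-cocycles in [FPS]. We then induct over boundary strata using formality (§§6–7). The proof gives no explicit norm bounds.

## 2. Cochains on pants decompositions

Surfaces are connected, oriented, of finite type and without boundary, with $\chi<0$. Put $\xi(S)=3g-3+n$. The group $\mathrm{Mod}(S)$ may permute punctures. Curves are simple, essential, non-peripheral and taken up to isotopy. Two curves *cross* if their intersection number is positive. The components of the complement of a multicurve are regarded as punctured surfaces.

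Let $\mathcal P$ be the set of pants decompositions of $S$. Let $E=E(S)$ be the simplicial set whose $m$-simplices are all tuples $x=(p_0,\dots,p_m)\in\mathcal P^{m+1}$. Its unnormalised chain complex $C_*(E)$ is acyclic and carries the $\ell^1$-norm. Put $\sigma(x)=p_0\cap\dots\cap p_m$. For a multicurve $\sigma$, put
$$E_\sigma=\{x:\sigma\subset\sigma(x)\}=\prod_{Y\in\pi_0(S\setminus\sigma)}E(Y),\qquad E^{\rm red}=\bigcup_{\sigma\ne\emptyset}E_\sigma .$$

A curve that crosses no $p_i$ belongs to every $p_i$. So a simplex outside $E^{\rm red}$ fills $S$, and
$$\text{every simplex outside }E^{\rm red}\text{ has finite stabiliser.}\tag{2.1}$$
Applying this to the components of $S\setminus\sigma(x)$ shows that the twists about $\sigma(x)$ generate a finite-index subgroup of the stabiliser of any $x$.

We use the following facts [Wo, HK]. With the Weil–Petersson metric, $\overline{\mathcal T}=\overline{\mathcal T}(S)$ is a complete CAT(0) space, and $\overline{\mathcal T}/\Gamma_{g,n}=\overline{\mathcal M}_{g,n}$. The locus $\overline{\mathcal T}_\sigma$ where $\sigma$ is pinched is closed, convex and isometric to $\prod_Y\overline{\mathcal T}(Y)$. Twists about $\sigma$ fix it pointwise. For $p\in\mathcal P$ it is a single point $o_p$.

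**Lemma 2.1.** *Let $\Gamma\le\mathrm{Mod}(S)$ have finite index. There are equivariant, augmentation-preserving chain maps $C_*(E)\to C_*(\overline{\mathcal T})$ that send each $x$ into $C_*(\overline{\mathcal T}_{\sigma(x)})$. They all induce the same map $H_*(C_*(E)_\Gamma)\to H_*(\overline{\mathcal T}/\Gamma)$, and it is an isomorphism.*

*Proof.* The space $\overline{\mathcal T}_{\sigma(x)}$ is contractible, and the stabiliser of $x$ acts on it through a finite group. The acyclic carrier argument, with averaging over these finite groups, shows that any two such maps are equivariantly homotopic.

Let $\Delta$ be the full simplicial complex on $\mathcal P$. Define $\beta:\Delta\to\overline{\mathcal T}$ by sending $\sum t_pp$ to the minimiser of $\sum t_p\,d(o_p,\cdot)^2$. By convexity, $\beta$ induces a chain map of the required kind.

Let $L$ exceed the Bers bound for the total length of a shortest pants decomposition. The functions $X\mapsto\max(0,L-\ell_X(p))$ are continuous and have no common zero. By the collar lemma they form a locally finite family. Normalising them gives an equivariant map $\overline{\mathcal T}\to\Delta$. Linear and geodesic homotopies show that it is an equivariant homotopy inverse of $\beta$.

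Finally, $C_*(E)_\Gamma$ computes $H_*(\Delta/\Gamma)$. To see this, filter by the skeleta of $\Delta$, and use that the stabiliser of a simplex acts on it through a finite group. ∎

Thus the invariant cochains on $E$ compute $H^*(\overline{\mathcal T}/\Gamma)$. Point stabilisers in $\mathcal P$ are virtually abelian, hence amenable. So the bounded invariant cochains compute $H^*_b(\Gamma)$, via an orbit map $\Gamma\to\mathcal P$ [Fr, Ch. 4]. The inclusion of bounded cochains defines $\bar c$.

Any two equivariant maps $E\Gamma\to\overline{\mathcal T}$ are homotopic along geodesics. Hence the map $H^*(\overline{\mathcal T}/\Gamma)\to H^*(\Gamma)$ induced by the orbit map is restriction. This proves the factorisations in Theorems A and C.

## 3. Filling cycles

In §§3–4 assume $\xi(S)\ge2$. Let $\mathcal C$ be the curve graph. Make $\mathcal P$ a graph by joining pants decompositions that share a curve. Choosing a curve from each $p$ gives a quasi-isometry $\mathcal P\to\mathcal C$, so both graphs are hyperbolic [MM1]. The *hull* of a subset of $\mathcal P$ is the union of the geodesics between its points.

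Let $A_R\subset E$ consist of $E^{\rm red}$ together with all tuples whose pairwise intersection numbers are at most $R$. In each dimension, $A_R\setminus E^{\rm red}$ has finitely many orbits. A chain has *size at most $N$* if it lies in $A_N$, has norm at most $N$, and its vertex set has diameter at most $N$.

**Proposition 3.1.** *For all $j,N\ge0$ there is $N'$ such that every reduced integral $j$-cycle of size at most $N$ bounds an integral chain of size at most $N'$.*

We recall some facts about subsurface projections. A *domain* is a connected essential subsurface other than a pair of pants; annuli and $S$ are allowed. The *curves of* a domain $Y$ are its non-peripheral curves, or its core if it is an annulus. A curve *cuts* $Y$ if it crosses a curve of $Y$. Complete markings, and curves that cut $Y$, have projections $\pi_Y$ to the curve graph $\mathcal C(Y)$. Write $d_Y$ for the distance between projections. There is $B=B(S)$ with the following properties.

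- **(P1)** Each $\mathcal C(Y)$ is $B$-hyperbolic. Non-crossing curves that cut $Y$ have $d_Y\le B$ [MM1, MM2].
- **(P2)** The distance between markings $x,y$ in the marking graph and $\sup_Yd_Y(x,y)$ are each bounded in terms of the other [MM2]. The same holds for $i(\alpha,x)$ and $\sup\{d_Y(\alpha,x):\alpha\text{ cuts }Y\}$ [BKMM, §3].
- **(P3)** If a component $\gamma$ of $\partial Y$ cuts $Z$ and $d_Y(x,y)>B$, then $d_Z(x,\gamma)\le d_Z(x,y)+B$. This follows from bounded geodesic image [MM2] when $Y\subset Z$, and from Behrstock's inequality [Be] otherwise.
- **(P4)** For any three markings there is a marking whose projection to every $\mathcal C(Y)$ is within $B$ of a centre of the triangle formed by their projections [BM].

We also use standard facts about median algebras (see [B2]). A finitely generated median algebra is finite. A finite one is the vertex set of a CAT(0) cube complex, in which convex subsets span convex subcomplexes.

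*Proof of Proposition 3.1.* Fix a non-principal ultrafilter $\omega$ on $\mathbb N$. In Steps 1–4, curves, domains, markings and pants decompositions mean sequences of such objects, up to equality $\omega$-almost everywhere. Relations between them are understood $\omega$-almost everywhere. A numerical quantity is *finite* if it is bounded on a set in $\omega$.

**Step 1: a median algebra.** Let $M$ be the set of markings modulo finite distance. For a domain $Y=(Y_i)$, let $T_Y$ be $\prod_i\mathcal C(Y_i)$ modulo finite distance. Centres of triangles make $T_Y$ a median algebra, because the median identities hold up to bounded error in hyperbolic graphs. By (P2), the projections embed $M$ in $\prod_YT_Y$. By (P4), the image is a subalgebra.

For a curve $\alpha$, the set
$$P_\alpha=\{v\in M:\pi_Y(v)=\pi_Y(\alpha)\text{ for all }Y\text{ cut by }\alpha\}$$
is convex. By (P2), it consists of the classes of markings having finite intersection with $\alpha$.

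Let $\mathcal C^\omega$ be the simplicial complex of multicurves. For $v\in M$ let $\mathcal C_v$ be its full subcomplex on $\{\alpha:v\in P_\alpha\}$. We can represent $v$ by $(g_ix_0)$, with $g_i\in\mathrm{Mod}(S)$ and $x_0$ a fixed ordinary marking. The vertices of $\mathcal C_v$ are then the sequences $(g_i\alpha_0)$ with $\alpha_0$ an ordinary curve. So $\mathcal C_v$ is a copy of the ordinary curve complex, and is connected.

There are finitely many orbits of ordinary $l$-tuples of curves with a given bound on intersection numbers. Hence a finite set of curves lies in some $\mathcal C_v$ exactly when its pairwise intersection numbers are finite. If the set fills, then it cuts every domain, so $v$ is unique.

**Step 2: a distinguished curve.** Let $F\subset M$ be finite with $|F|\ge2$. Let $\mathcal Y(F)$ be the nonempty set of domains $Y$ such that $\pi_Y$ is non-constant on $F$. Let $F^\perp$ be the set of curves that cut no member of $\mathcal Y(F)$. Note that $F\subset P_\alpha$ implies $\alpha\in F^\perp$.

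*Claim. If $F^\perp\neq\emptyset$, then some $\beta\in F^\perp$ crosses no member of $F^\perp$. Every such $\beta$ satisfies $F\subset P_\beta$.*

Strictly increasing chains of subsurfaces filled by curves have length bounded in terms of $S$. So $F^\perp$ is already determined by finitely many members of $\mathcal Y(F)$. Let $W$ be the possibly disconnected subsurface that they fill. Then $F^\perp$ consists of the curves that can be isotoped off $W$. Thus $W\ne S$, and any essential boundary curve of $W$ can serve as $\beta$.

For the second assertion, suppose $\beta$ cuts $Z$. Then $\pi_Z$ is constant on $F$. Choose a curve $\zeta$ of $Z$ that crosses $\beta$. Then $\zeta\notin F^\perp$, so $\zeta$ cuts some $Y\in\mathcal Y(F)$. It is not a curve of $Y$, since $\beta$ does not cut $Y$. Hence $\zeta$ crosses a component $\gamma$ of $\partial Y$, and $\gamma$ cuts $Z$.

Apply (P3) to two points of $F$ with different projections to $T_Y$. It shows that the constant value of $\pi_Z$ on $F$ is $\pi_Z(\gamma)$. Since $\beta$ does not cross $\gamma$, this equals $\pi_Z(\beta)$ by (P1). This proves the Claim.

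In particular, $\bigcap_{v\in F}\mathcal C_v$ is either empty or a cone with apex $\beta$.

**Step 3: the nerve.** Fix a component $\mathcal C_0$ of $\mathcal C^\omega$. It is covered by the $\mathcal C_v$ with $v$ in one fibre $M_0$ of $\pi_S$. This fibre is a subalgebra. Let $\mathcal N$ be the nerve of the cover. It is connected, and its simplices are the finite subsets of $M_0$ contained in some $P_\alpha$. We show that $\mathcal N$ is acyclic.

Take a finite set $F\subset M_0$ spanning a connected subcomplex of $\mathcal N$. Let $\Pi$ be the subalgebra it generates, and let $Q$ be the associated cube complex. It suffices to show that the full subcomplex $\mathcal N[\Pi]$ is contractible.

Any hyperplane of $Q$ separates $F$, since $F$ generates $\Pi$. So it separates two points of $F$ that lie in a common $P_\alpha$. By convexity it is dual to an edge $e\subset P_\alpha$, and $e^\perp\ne\emptyset$.

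If $\{u,w\}$ and $\{u',w'\}$ are parallel edges, oriented alike, then $u'=m(u,u',w')$ and $w'=m(w,u',w')$, where $m$ is the median. Thus $\pi_Yu=\pi_Yw$ implies $\pi_Yu'=\pi_Yw'$, and conversely. So all edges dual to the hyperplane have the same set $\mathcal Y$. By the Claim, they all lie in a single $P_\beta$. It follows that every cube of $Q$ has its vertices in some $P_\beta$.

The finitely many nonempty sets $P_\beta\cap\Pi$ therefore span convex subcomplexes that cover $Q$. They also span simplices that cover $\mathcal N[\Pi]$. These two covers have the same nerve, and all their nonempty intersections are contractible. Hence $\mathcal N[\Pi]\simeq Q$ is contractible.

Now consider the integral Mayer–Vietoris spectral sequence of the cover $\{\mathcal C_v\}$. By Step 2, $E^1_{p,q}=0$ for $p,q>0$, and the row $q=0$ computes $H_*(\mathcal N)$. So the inclusions induce an isomorphism
$$\bigoplus_{v\in M_0}\widetilde H_*(\mathcal C_v;\mathbb Z)\cong\widetilde H_*(\mathcal C_0;\mathbb Z).\tag{3.1}$$

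**Step 4: acyclicity.** Consider tuples of pants decompositions whose curves lie in $\mathcal C_0$. Let $D$ consist of those with a common curve. Let $E_v$ consist of those with all curves in $\mathcal C_v$. Put $D_v=D\cap E_v$ and $A=D\cup\bigcup_vE_v$.

A simplex of $A\setminus D$ fills, so it lies in exactly one $E_v$. Each $E_v$ is acyclic. Therefore, with integer coefficients,
$$H_{j+1}(A,D)=\bigoplus_vH_{j+1}(E_v,D_v)=\bigoplus_v\widetilde H_j(D_v).$$
Cover $D$ by the subcomplexes of tuples containing a given curve. The nonempty intersections are acyclic, and the nerve is $\mathcal C_0$. The induced cover of $D_v$ has the same property, with nerve $\mathcal C_v$. The connecting map $H_{j+1}(A,D)\to\widetilde H_j(D)$ is thus identified with (3.1). Hence $A$ is acyclic over $\mathbb Z$.

**Step 5: conclusion.** Suppose the proposition fails. Choose ordinary $j$-cycles $z_i$ of size at most $N$ with no filling of size at most $i$. For $\omega$-almost all $i$ they have the same coefficients and the same pattern of coincidences among vertices. Their diameters are bounded, so they define a cycle in $A$ for one component $\mathcal C_0$. This cycle bounds a finite integral chain in $A$. Representing that chain by a sequence gives fillings of $\omega$-almost all $z_i$ of uniformly bounded size, a contradiction. ∎

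**Corollary 3.2.** *Given $j\ge1$, $l$ and $R$, there is $R'$ with the following property. Let $F\subset\mathcal P$ have at most $l$ points, and let $z$ be a real $j$-cycle in $A_R$ with vertices within $R$ of the hull of $F$. Then $z=\partial w$ for a chain $w$ in $A_{R'}$ with vertices within $R'$ of the hull, and $\|w\|\le R'\|z\|$.*

*Proof.* All bounds below depend only on $S,j,l,R$. Let $U$ be the $R$-neighbourhood of the hull, and let $A_R[U]$ be the part of $A_R$ with vertices in $U$. Tree approximation gives a simplicial tree $T$ and uniformly coarsely Lipschitz maps $a:U\to T^{(0)}$ and $b:T^{(0)}\to\mathcal P$, with $ba$ uniformly close to the identity.

Extend $a$ to a chain map $C_*(A_R[U])\to C_*(T)$ by sending edges to geodesics and higher simplices to zero. Extend $b$ to $C_*(T)\to C_*(E^{\rm red})$ using geodesics in $\mathcal P$. Let $\rho$ be the composite. A tree has no nonzero cycles of positive degree, so $\rho z=0$.

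For simplices $x$ of dimension at most $j$, define $hx$ inductively as a filling of the reduced integral cycle $x-\rho x-h\partial x$. Take $hx=0$ if this cycle is zero. By induction and Proposition 3.1, we can take $hx$ of bounded size and within bounded distance of $x$. Then $w=hz$ works. ∎

## 4. A bicombing of bounded area

In this section $C$ denotes a constant depending only on $S$, which may change from line to line.

**Proposition 4.1.** *There is a $\mathrm{Mod}(S)$-equivariant linear map $\phi:C_1(E)\to C_1(E^{\rm red})$ such that:*

1. *$\partial\phi=\partial$, and $\phi$ is the identity on $C_1(E^{\rm red})$;*
2. *the vertices of $\phi(p,q)$ lie within $C$ of the hull of $\{p,q\}$;*
3. *$\|\phi(\partial x)\|\le C$ for every $2$-simplex $x$.*

*Proof.* Let $d$ be the metric on $\mathcal C$ and $\delta$ a hyperbolicity constant. Let $G(a,b)=G(b,a)$ be the set of curves on tight geodesics from $a$ to $b$. It contains the vertices of a geodesic from $a$ to $b$. We need two further facts.

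- **(T1)** Each $\gamma\in G(a,b)$ lies on a geodesic from $a$ to $b$ such that $\gamma\in G(a',b')$ whenever $a',b'$ lie on it, on opposite sides of $\gamma$ and at distance at least $2$ from $\gamma$. To see this, truncate a tight multigeodesic and retighten next to the new endpoints ([MM2, Lemma 4.5], [We, §3]).
- **(T2)** For every $r$ there are $\ell,K$ as follows. If $c$ lies on a geodesic $[a,b]$ at distance at least $\ell$ from its ends, then at most $K$ curves within $r$ of $c$ belong to $\bigcup\{G(a',b'):d(a,a'),d(b,b')\le r\}$.

Fact (T2) is Bowditch's theorem [B1, Theorem 1.2]; see also [We]. The version in [We] counts curves within $2\delta$ of $c$. This suffices, because the curves in question lie within $2\delta$ of $[a,b]$.

**Step 1: slowly varying finite sets.** Write $(a|b)_\gamma$ for the Gromov product. Let $\rho_\gamma(a,b)$ be the infimum of $\sum_{i=1}^n e^{-\epsilon(a_{i-1}|a_i)_\gamma}$ over all sequences $a=a_0,\dots,a_n=b$ with $n\ge1$. It satisfies the triangle inequality. For small $\epsilon>0$, the usual estimate for visual metrics [BH, III.H.3.21] gives
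$$\tfrac12e^{-\epsilon(a|b)_\gamma}\le\rho_\gamma(a,b)\le e^{-\epsilon(a|b)_\gamma}.$$
Define
$$t_\gamma(a,b)=\inf\{\rho_\gamma(a,a')+\rho_\gamma(b,b'):\gamma\in G(a',b')\},\qquad V_s(a,b)=\{\gamma:t_\gamma(a,b)<s\}.$$
These are symmetric in $a,b$, and
$$|t_\gamma(a,b)-t_\gamma(a,c)|\le e^{-\epsilon(b|c)_\gamma}.\tag{4.1}$$

There are $r\ge1$ and $\tau>0$ such that the following hold for all $s\in[\tau,2\tau]$.

- **(V1)** $V_s(a,b)$ lies within $r$ of $[a,b]$, and $d(a,\cdot)$ takes each value at most $C$ times on it.
- **(V2)** $d(a,\cdot)$ takes every integer value in $[C,d(a,b)-C]$ on $V_s(a,b)$.

To prove (V1), let $\gamma\in V_{2\tau}(a,b)$. Then $\gamma\in G(a',b')$ for some $a',b'$ with
$$(a|a')_\gamma,\ (b|b')_\gamma\ \ge\ \lambda:=\lfloor\epsilon^{-1}\log(1/(4\tau))\rfloor .$$
Since $(a'|b')_\gamma=0$, hyperbolicity gives $(a|b)_\gamma=O(\delta)$ when $\lambda$ is large. So $\gamma$ is $O(\delta)$-close to a vertex $c$ of $[a,b]$. On the geodesic from $a'$ to $b'$ given by (T1), take the two points at distance $\lambda$ from $\gamma$. They are $O(\delta)$-close to two points of $[a,b]$ that depend only on $c$, one on each side of $c$ at distance $\lambda-O(\delta)$. Choose $r$ larger than these errors, which do not depend on $\lambda$. For $\tau$ small enough, (T1) and (T2) now bound the number of $\gamma$ associated with a given $c$.

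For (V2), note that $t_\gamma(a,b)\le e^{-\epsilon d(\gamma,a)}+e^{-\epsilon d(\gamma,b)}$ when $\gamma\in G(a,b)$.

**Step 2: a path through $V_s(a,b)$.** We order these sets by a counting function, as in Rips–Sela [RS]. Put $V=V_s(a,b)$ and $|v|=d(a,v)$. By (V1), $d(u,v)$ differs from $\big||u|-|v|\big|$ by at most $4r$ on $V$. For $v\in V$ define
$$h(v)=\sum_{u\in V,\ d(u,v)>10r}\operatorname{sgn}(|v|-|u|).$$
Each sign records the order of $u$ and $v$ along $[a,b]$. So exchanging $a$ and $b$ replaces $h$ by $-h$. By (V1) and (V2),
$$|v|-|u|-C\le h(v)-h(u)\le C(|v|-|u|+1)\qquad\text{when }|u|\le|v|.\tag{4.2}$$

Let $J$ be the integer interval $[\min h,\max h]$, and define the *windows* $W_j=\{v\in V:|h(v)-j|\le L\}$. By (V2) and (4.2), $h(V)$ has bounded gaps in $J$. We can therefore fix $L$ and $D$ so that, whenever $d(a,b)\ge D$, every $W_j$ with $j\in J$ has diameter between $3$ and $C$.

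A finite set $W$ of curves of diameter at least $3$ fills, so it has finite stabiliser. We can thus choose, equivariantly in $W$, a finitely supported probability measure $\nu(W)$ on the pants decompositions that contain a curve of $W$.

Put $p\wedge q=\frac12((p,q)-(q,p))$ and extend bilinearly. For probability measures, $\partial(\mu\wedge\mu')=\mu'-\mu$ and $\|\mu\wedge\mu'\|\le1$. Given $a\in p$ and $b\in q$, consider the sequence
$$p,\ \nu(W_{\min J}),\ \nu(W_{\min J+1}),\ \dots,\ \nu(W_{\max J}),\ q.$$
If $d(a,b)<D$, use the sequence $p,q$ instead. Call the wedge of two consecutive terms a *step*, and let $\psi_s(p,a;q,b)$ be the sum of the steps.

This chain is equivariant and antisymmetric, and has boundary $q-p$. Its edges have bounded length and lie near the hull of $\{p,q\}$. Each step lies over a bounded range of values of $d(a,\cdot)$, and at most $C$ steps lie over each value.

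**Step 3: cancellation.** Fix $s$ and curves $a\in p_0$, $b\in p_1$, $c\in p_2$. Put
$$z_s=\psi_s(p_0,a;p_1,b)+\psi_s(p_1,b;p_2,c)+\psi_s(p_2,c;p_0,a).$$
Let $V=V_s(a,b)$ and $V'=V_s(a,c)$, with heights $h,h'$ and windows $W_j,W'_j$. Put $m_a=(b|c)_a$. Let $N_a(s)$ be the number of $v\in V\triangle V'$ with $|v|\le m_a$. Removing their values $|v|$ from $(0,m_a)$ leaves at most $N_a(s)+1$ open intervals.

Over each such interval $I$, the sets $V$ and $V'$ agree. Suppose $|v|\in I$ is more than $10r$ from the ends of $I$. Then each point $u$ with $|u|\notin I$ contributes a sign to $h(v)$ or $h'(v)$ that does not depend on $v$. So $h'(v)-h(v)$ is an integer $e_I$ independent of $v$.

Windows have bounded diameter. Hence $W'_{j+e_I}=W_j$ for the windows lying over $I$ at distance more than $C$ from its ends. By (4.2), their indices are far from the ends of both index intervals. The corresponding steps therefore cancel in $z_s$. Of the steps of these two sides that lie over $[0,m_a]$, all but $C(N_a(s)+1)$ cancel in this way. If either side is shorter than $D$, then $m_a<D$ and this bound is trivial.

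Argue in the same way at $b$ and $c$. Since $m_a+m_b=d(a,b)$, and similarly for the other sides, all but boundedly many steps are accounted for, and none is cancelled twice. Thus
$$\|z_s\|\le C\big(1+N_a(s)+N_b(s)+N_c(s)\big).$$

**Step 4: averaging.** We have $(b|c)_v\ge m_a-|v|$. By (4.1) and (V1),
$$\int_\tau^{2\tau}N_a(s)\,ds\le\sum_{\substack{v\in V_{2\tau}(a,b)\cup V_{2\tau}(a,c)\\ |v|\le m_a}}e^{-\epsilon(m_a-|v|)}\le C.$$
Let $\psi(p,q)$ be the average of $\psi_s(p,a;q,b)$ over $s\in[\tau,2\tau]$, $a\in p$ and $b\in q$. This is a finite chain, and $\psi$ satisfies (2) and (3).

Replace each edge outside $E^{\rm red}$ by a convex combination of geodesic paths in $\mathcal P$, chosen equivariantly using (2.1). The edges involved have bounded length, so norms grow by a bounded factor. Finally, redefine the value on each $(p,q)\in E^{\rm red}$ to be $(p,q)$, which is a bounded change. The result is $\phi$. ∎

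## 5. Extending boundedness

**Theorem 5.1.** *Let $S$ be any surface, let $\Gamma\le\mathrm{Mod}(S)$ have finite index, and let $k\ge2$. Let $c$ be a $\Gamma$-invariant $k$-cocycle on $E$ that is bounded on $E^{\rm red}$. Then there is a $\Gamma$-invariant cochain $\eta$, vanishing on $E^{\rm red}$, such that $c-\delta\eta$ is bounded.*

*Proof.* If $\xi=0$, every cochain is bounded.

If $\xi=1$, then $\mathcal P=\mathbb P^1(\mathbb Q)$ and $\overline{\mathcal T}/\Gamma$ is a closed connected surface. The circular-order cocycle on $\mathcal P$ is bounded, and it pairs nontrivially with the cycle formed by the antisymmetrised Farey triangles. By Lemma 2.1 it spans the cohomology in degrees at least two. So $c-\delta\eta$ is bounded for some invariant $\eta$. Here $E^{\rm red}$ consists of the constant tuples, which form finitely many orbits in each dimension. We may therefore reset $\eta$ to zero on it.

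Now let $\xi\ge2$. We extend the map of Proposition 4.1 to an equivariant chain map $\phi:C_*(E)\to C_*(E)$ that is the identity on $C_*(E^{\rm red})$. We require constants $R_m$, for $m\ge2$, such that for every $m$-simplex $x$ the chain $\phi(x)$ lies in $A_{R_m}$, has norm at most $R_m$, and lies within $R_m$ of the hull of $x$.

Let $x\notin E^{\rm red}$ represent an orbit of $m$-simplices. The cycle $\phi(\partial x)$ has bounded norm, by Proposition 4.1 if $m=2$ and by induction if $m>2$. It also satisfies the hypotheses of Corollary 3.2 uniformly. Fill it using that corollary, average over the finite stabiliser of $x$, and extend equivariantly. This constructs $\phi$.

By (2.1) and the acyclicity of $E$, there is an equivariant homotopy $h$, vanishing on $C_*(E^{\rm red})$, with $\mathrm{id}-\phi=\partial h+h\partial$. Put $\eta=c\circ h$, so that $c-\delta\eta=c\circ\phi$. The cocycle $c$ is bounded on $A_{R_k}$, which has only finitely many orbits of $k$-simplices outside $E^{\rm red}$. Hence $c\circ\phi$ is bounded. ∎

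## 6. Induction over boundary strata

To apply Theorem 5.1 we need bounded cocycles on the various $E_\sigma$ that agree on overlaps. We obtain them as products of differential forms, because these products are strictly graded-commutative.

### Operads and systems

Fix a surface $S_0$. From now on we consider only surfaces homeomorphic to a component of some $S_0\setminus\sigma$, including $S_0$ itself.

An *operad* $O$ assigns to each such $S$ a $\mathbb Z$-graded chain complex $O(S)$, functorially in isotopy classes of orientation-preserving homeomorphisms. It also has natural chain maps
$$\mu_\sigma:\bigotimes_{Y\in\pi_0(S\setminus\sigma)}O(Y)\to O(S),$$
with $\mu_\emptyset=\mathrm{id}$ and $\mu_\tau=\mu_\sigma\circ\bigotimes_Y\mu_{\tau\cap Y}$ for $\sigma\subset\tau$. This is a variant of the modular operads of Getzler and Kapranov. Examples are the constant operad $\mathbb R$, and the singular chains $C_*(\overline{\mathcal T})$ with the shuffle product.

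Let $\Omega_m$ be the algebra of polynomial differential forms on $\Delta^m$. An *$O(S)$-valued form* on $E(S)$ assigns to each $m$-simplex an element of $\Omega_m\otimes O(S)$, compatibly with face maps. Its degree is form degree minus chain degree. A *system* in $O$ is a family of closed $O(S)$-valued forms $f_S$ of degree zero, natural under homeomorphisms, such that
$$f_S(x)=\mu_\sigma\Big(\prod_Yf_Y(x_Y)\Big)\qquad\text{for }x=(x_Y)\in E_\sigma.\tag{6.1}$$

By Stokes' theorem, $x\mapsto(-1)^{m(m-1)/2}\int_{\Delta^m}f_S(x)$ is an equivariant chain map $C_*(E)\to O(S)$. If a subgroup $N$ acts trivially on $O(S)$, it induces
$$f_*:H_*(C_*(E)_N)\to H_*(O(S)).$$

Put $O[t,dt]=\Omega_1\otimes O$. Two systems are *homotopic* if they are the values at $t=0$ and $t=1$ of a system in $O[t,dt]$. Homotopic systems have the same $f_*$, since the two evaluations agree on homology.

**Lemma 6.1.** *Let $u:O'\to O$ be a surjective quasi-isomorphism of operads, and let $f$ be a system in $O$. Any system lifting $f$ on the surfaces with $\xi<n$ extends to one on those with $\xi\le n$. In particular, $f$ lifts.*

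*Proof.* It suffices to treat one $S$ of each homeomorphism type with $\xi(S)=n$, equivariantly. On $E^{\rm red}$, define the lift by (6.1) with $\sigma=\sigma(x)$. By associativity and induction, (6.1) then holds for every nonempty $\sigma\subset\sigma(x)$. This also gives compatibility with faces.

Extend over the remaining orbits of simplices by induction on dimension. The restriction $\Omega_m\to\Omega(\partial\Delta^m)$ is surjective; let $K_m$ be its kernel. The map
$$\Omega_m\otimes O'(S)\to\big(\Omega(\partial\Delta^m)\otimes O'(S)\big)\times_{\Omega(\partial\Delta^m)\otimes O(S)}\big(\Omega_m\otimes O(S)\big)$$
is surjective, with acyclic kernel $K_m\otimes\ker u$. So it is surjective on closed elements. Choose a closed lift and average it over the stabiliser, which is finite by (2.1). ∎

### Formality

Call a family of normal finite-index subgroups $N_S\lhd\mathrm{Mod}(S)$, preserved by homeomorphisms, *admissible* if:

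- each $X(S)=\overline{\mathcal T}(S)/N_S$ is a projective variety with finite quotient singularities;
- homeomorphisms induce morphisms of these varieties;
- the inclusions of strata descend to morphisms $\prod_YX(Y)\to X(S)$.

The pure mapping class groups form an admissible family, with $X(S)=\overline{\mathcal M}_{g,n}$.

We use the following theorem of Cirici and Horel [CH]. *On complex varieties whose $H^k$ is pure of weight $k$ for every $k$, the singular chain functor is connected to the homology functor by a zigzag of quasi-isomorphisms of lax symmetric monoidal functors.* The case of the moduli spaces $\overline{\mathcal M}_{g,n}$ is due to [GNPR].

Projective varieties with finite quotient singularities have pure cohomology. So for an admissible family, the operads $C_*(X)$ and $H_*(X)$ are connected by a zigzag of quasi-isomorphisms. The groups $N_S$ act trivially on every term of the zigzag.

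**Lemma 6.2.** *For an admissible family, there is a system $f$ in $H_*(X)$ such that every $f_*:H_*(C_*(E(S))_{N_S})\to H_*(X(S))$ is an isomorphism.*

*Proof.* Lift the constant system $1$ along the augmentation $C_*(\overline{\mathcal T})\to\mathbb R$, and push it forward to $C_*(X)$. By (6.1) and Lemma 2.1, this system induces isomorphisms.

We transport it along the zigzag. Systems can be pushed forward along any map. To go backwards along a quasi-isomorphism $O'\to O$, form $P=O'\times_OO[t,dt]$ using evaluation at $0$. Evaluation at $1$ is a surjective quasi-isomorphism $P\to O$. Lift along it by Lemma 6.1, and push forward along the quasi-isomorphism $P\to O'$. Each operation preserves the property of inducing isomorphisms. ∎

### Making systems bounded

A form with values in a finite-dimensional space $V$ is *bounded* if, for each $m$, its values on $m$-simplices form a bounded subset of a finite-dimensional subspace of $\Omega_m\otimes V$. Products and differentials of bounded forms are bounded. So are the cochains obtained by integrating them.

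**Proposition 6.3.** *Let $H$ be a non-negatively graded operad with zero differential and $H_1=0$. Suppose that each $H(S)$ is finite-dimensional and that $\mathrm{Mod}(S)$ acts on it through a finite group. Then every system $f$ in $H$ is homotopic to a system of bounded forms.*

*Proof.* We construct a system $F$ in $H[t,dt]$, with $F|_{t=0}=f$ and $F|_{t=1}$ bounded, by induction on $\xi$. Given $F$ in lower complexity, extend it to $S$ by applying Lemma 6.1 to evaluation at $0$.

The form $\varphi=F_S|_{t=1}$ is bounded on $E^{\rm red}$. This follows from (6.1) and induction, because there are finitely many orbits of multicurves and the action on $H(S)$ is through a finite group. Write $\varphi=\sum_k\varphi_k$, where $\varphi_k$ is a closed $k$-form with values in $H_k(S)$. Then $\varphi_0$ is constant and $\varphi_1=0$.

Let $k\ge2$ and put $c=\int\varphi_k$. Apply Theorem 5.1 to the coordinates of $c$, with $\Gamma$ the kernel of the action on $H(S)$. Then average over $\mathrm{Mod}(S)/\Gamma$. This gives an equivariant cochain $\eta$, vanishing on $E^{\rm red}$, with $c-\delta\eta$ bounded.

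Let $\mathsf w$ be the Whitney chain map from cochains to forms, and let $\mathsf s$ be Dupont's homotopy [Du], so that
$$\mathrm{id}-\mathsf w\textstyle\int=d\mathsf s+\mathsf sd.$$
Both are given on each $m$-simplex by a fixed linear operator, compatibly with faces. In particular they preserve boundedness, and $\mathsf s\varphi_k$ is bounded on $E^{\rm red}$.

Extend $\mathsf s\varphi_k|_{E^{\rm red}}$ to a form $b$ on $E$, one skeleton at a time, using fixed linear sections of the maps $\Omega_m\to\Omega(\partial\Delta^m)$. The form $b$ is bounded and equivariant. Now $\theta_k=\mathsf w\eta+\mathsf s\varphi_k-b$ is equivariant and vanishes on $E^{\rm red}$, and
$$\varphi_k-d\theta_k=\mathsf w(c-\delta\eta)+db$$
is bounded.

Replace $F_S$ by $F_S-d\big(t\sum_{k\ge2}\theta_k\big)$. This changes nothing on $E^{\rm red}$ or at $t=0$, and it makes the value at $t=1$ bounded. ∎

**Proof of Theorem A.** Take the admissible family of pure mapping class groups. We have $H_1(\overline{\mathcal M}_{g,n})=0$ for all $g,n$ [AC]. By Lemma 6.2 and Proposition 6.3, there is a bounded system $f$ in $H_*(\overline{\mathcal M})$ for which $f_*$ is an isomorphism.

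Every linear functional on $H_k(C_*(E)_{\Gamma_{g,n}})$ is therefore of the form $\lambda\circ f_*$. It is represented by the bounded invariant cocycle $x\mapsto\pm\lambda\big(\int f_S(x)\big)$. By §2, this says that $\bar c$ is surjective. ∎

## 7. Proof of Theorem C

Let $\Gamma\le\mathrm{Mod}(S_0)$ have finite index.

**An admissible family.** We choose normal finite-index subgroups $N_S$, contained in the pure mapping class groups, by downward induction on $\xi$. Start with $N_{S_0}\le\Gamma$. For a multicurve $\sigma$ in $S$, the elements of $N_S$ that fix each curve of $\sigma$ with its orientation have finite-index image in $\prod_Y\mathrm{Mod}(Y)$. We require this image to contain $\prod_YN_Y$. This can be arranged because there are finitely many pairs $(S,\sigma)$ up to homeomorphism.

By [HV], each $X(S)$ is a compact complex space with finite quotient singularities. It is finite over the Deligne–Mumford space, hence projective. The structure maps are continuous lifts of holomorphic maps through finite maps, and their sources are normal. So they are holomorphic by Riemann's extension theorem, and hence algebraic. The family is therefore admissible.

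Put $N=N_{S_0}$. The space $\mathcal I_\Gamma$ is the image of $\mathcal I_N$. By averaging, a class on $\overline{\mathcal T}/\Gamma$ lies in the image of $\bar c$ exactly when its pullback to $X(S_0)$ does. So it suffices to treat $\Gamma=N$.

**The image lies in the annihilator.** Since $H^1_b(N_Y)=0$, Hahn–Banach duality shows that every class in $H_1(C_*(E(Y))_{N_Y})$ has zero $\ell^1$-seminorm. The shuffle map
$$\bigotimes_YC_*(E(Y))_{N_Y}\to C_*(E(S_0))_N$$
is bounded in each degree. It induces the structure map of $H_*(X)$, because the barycentre maps of Lemma 2.1 commute with products. Hence every class in $\mathcal I_N$ has zero seminorm, and the image of $\bar c$ annihilates $\mathcal I_N$.

**The image is the whole annihilator.** By associativity, the quotients $H(S)=H_*(X(S))/\mathcal I_{N_S}$ form an operad, and $H_1=0$. Push the system of Lemma 6.2 forward to $H$ and apply Proposition 6.3. We obtain a bounded system for which $f_*$ is surjective. The functionals $\lambda\circ f_*$, with $\lambda\in H(S_0)^*$, are represented by bounded cocycles. They span a space of dimension $\dim H(S_0)$, which is the dimension of the annihilator of $\mathcal I_N$. So the image of $\bar c$ equals that annihilator. ∎

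## References

- [A+] V. Arena, S. Canning, E. Clader, R. Haburcak, A. Q. Li, S. C. Mok, C. Tamborini, *Holomorphic forms and non-tautological cycles on moduli spaces of curves*, arXiv:2402.03874.
- [AC] E. Arbarello, M. Cornalba, *Calculating cohomology groups of moduli spaces of curves via algebraic geometry*, Publ. Math. IHÉS 88 (1998).
- [Be] J. Behrstock, *Asymptotic geometry of the mapping class group and Teichmüller space*, Geom. Topol. 10 (2006).
- [BKMM] J. Behrstock, B. Kleiner, Y. Minsky, L. Mosher, *Geometry and rigidity of mapping class groups*, Geom. Topol. 16 (2012).
- [BM] J. Behrstock, Y. Minsky, *Centroids and the rapid decay property in mapping class groups*, J. London Math. Soc. 84 (2011).
- [Bw] J. Bowden, *Asymptotic properties of MMM-classes*, arXiv:1509.02362.
- [B1] B. Bowditch, *Tight geodesics in the curve complex*, Invent. Math. 171 (2008).
- [B2] B. Bowditch, *Coarse median spaces and groups*, Pacific J. Math. 261 (2013).
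- [BH] M. Bridson, A. Haefliger, *Metric spaces of non-positive curvature*, Springer, 1999.
- [CGP] M. Chan, S. Galatius, S. Payne, *Tropical curves, graph complexes, and top weight cohomology of $\mathcal M_g$*, J. Amer. Math. Soc. 34 (2021).
- [CH] J. Cirici, G. Horel, *Mixed Hodge structures and formality of symmetric monoidal functors*, Ann. Sci. ENS 53 (2020).
- [De] P. Deligne, *Théorie de Hodge II, III*, Publ. Math. IHÉS 40 (1971), 44 (1974).
- [Du] J. Dupont, *Simplicial de Rham cohomology and characteristic classes of flat bundles*, Topology 15 (1976).
- [Fr] R. Frigerio, *Bounded cohomology of discrete groups*, AMS, 2017.
- [FPS] R. Frigerio, M. B. Pozzetti, A. Sisto, *Extending higher-dimensional quasi-cocycles*, J. Topol. 8 (2015).
- [GNPR] F. Guillén Santos, V. Navarro, P. Pascual, A. Roig, *Moduli spaces and formal operads*, Duke Math. J. 129 (2005).
- [Ha] U. Hamenstädt, *Signature of surface bundles and bounded cohomology*, arXiv:2011.05792.
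- [HV] V. Hinich, A. Vaintrob, *Augmented Teichmüller spaces and orbifolds*, Selecta Math. 16 (2010).
- [HK] J. Hubbard, S. Koch, *An analytic construction of the Deligne–Mumford compactification of the moduli space of curves*, J. Differential Geom. 98 (2014).
- [MM1] H. Masur, Y. Minsky, *Geometry of the complex of curves I*, Invent. Math. 138 (1999).
- [MM2] H. Masur, Y. Minsky, *Geometry of the complex of curves II*, Geom. Funct. Anal. 10 (2000).
- [Mi] I. Mineyev, *Straightening and bounded cohomology of hyperbolic groups*, Geom. Funct. Anal. 11 (2001).
- [Mo] S. Morita, *Characteristic classes of surface bundles and bounded cohomology*, in A Fête of Topology, Academic Press, 1988.
- [PW] S. Payne, T. Willwacher, *Weight two compactly supported cohomology of moduli spaces of curves*, arXiv:2110.05711.
- [RS] E. Rips, Z. Sela, *Canonical representatives and equations in hyperbolic groups*, Invent. Math. 120 (1995).
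- [To] O. Tommasi, *Rational cohomology of the moduli space of genus 4 curves*, Compos. Math. 141 (2005).
- [vZ] J. van Zelm, *Nontautological bielliptic cycles*, Pacific J. Math. 294 (2018).
- [We] R. Webb, *Combinatorics of tight geodesics and stable lengths*, Trans. Amer. Math. Soc. 367 (2015).
- [Wo] S. Wolpert, *Geometry of the Weil–Petersson completion of Teichmüller space*, Surv. Differ. Geom. 8 (2003).
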